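\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\area}{{\rm area}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\sms}{\smallsetminus}
\newcommand{\ol}{\overline}

\newtheorem{Defi}{Definition}[section]
\newtheorem{Prop}[Defi]{Proposition}
\newtheorem{Lemma}[Defi]{Lemma}
\newtheorem{Cor}[Defi]{Corollary}
\newtheorem{Thm}[Defi]{Theorem}

\begin{document}
\title{A Liv\v{s}ic theorem for translation surfaces and rational billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The geodesic flow of a translation surface has two kinds of compact orbits,
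closed geodesics and saddle connections. We show that they carry all the
obstructions to the cohomological equation: a sufficiently regular function on
the unit tangent bundle whose integrals over these orbits vanish is the
derivative along the flow of a continuous function. This holds in all
directions at once and applies to the billiard in every rational polygon. The
closed geodesics alone suffice if and only if they span the homology, and then
smooth data have smooth solutions.
\newline
The proof identifies the obstructions with boundary values of Cauchy integrals
on the Teichm\"uller disc and evaluates them by Hodge theory.
\end{abstract}
\maketitle

\section*{Introduction}

For a transitive Anosov flow, a H\"older function whose integral over every
periodic orbit vanishes is the derivative of a H\"older function along the
flow. This is Liv\v{s}ic's theorem (\cite{Li72}, see \cite{LMM86} for the
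smooth version). Its proof rests on the closing lemma of hyperbolic dynamics.
\par
We consider the same question for a translation surface $X$ with singular set
$\Sigma$. The geodesic flow lives on $X\times S^1$. It preserves the direction
$\theta$ and is generated by
$D_\theta=\cos\theta\,\partial_x+\sin\theta\,\partial_y$. The
{\em cohomological equation} is
$$ D_\theta\, u(\cdot,\theta)=f(\cdot,\theta). \eqno(*)$$
The compact orbits, that is the closed geodesics and the saddle connections,
occur in only countably many directions. In a typical direction there are none,
but Forni (\cite{Fo97}) found obstructions there of another kind, namely
invariant distributions that are not measures. Nevertheless the compact orbits
decide whether $(*)$ can be solved. We write $W$ for the Sobolev space of
functions on $X$ with one derivative in $L^2$.
\par
{\bf Theorem \ref{ThmA}:} {\em Let $X$ be any translation surface. Let $f$ be a
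Lipschitz function on $X\times S^1$ that lies in $H^s(S^1,L^2(X))$ for some
$s>3/2$. The integrals of $f$ over all closed geodesics and all saddle
connections vanish if and only if $(*)$ has a continuous solution that vanishes
on $\Sigma\times S^1$.}
\par
In particular the integrals of such an $f$ along all orbit segments are
uniformly bounded, whatever the Diophantine or ergodic properties of the
direction. By unfolding we obtain a Liv\v{s}ic theorem for the billiard in
every rational polygon (Cor.~\ref{billiard}).
\par
We also determine when the saddle connections can be omitted. We say that $X$
has {\em enough cylinders} if its closed geodesics span $H_1(X,\RR)$.
\par
{\bf Theorem \ref{ThmB}:} {\em Suppose that $X$ has enough cylinders, and let
$f\in H^s(S^1,L^2(X))$ with $s\geq 1$. The integrals of $f$ over closed
geodesics vanish if and only if $(*)$ has a solution in $H^{s-1}(S^1,W)$. On
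every other surface this fails for some smooth $f$.}
\par
So the solution loses one derivative in the direction, which is sharp, and gains
one on the surface. It is smooth if $f$ is (Cor.~\ref{smooth}). Almost every
surface in each stratum has enough cylinders, and so does the unfolding of every
acute rational triangle.
\par
For a fixed direction, $(*)$ is well understood by the work of Forni
(\cite{Fo97}, \cite{Fo21}) and of Marmi, Moussa and Yoccoz (\cite{MMY05}).
These results hold for almost every $\theta$, lose derivatives on $X$ and do not
involve periodic orbits. Forni and Moll (\cite{FM25}) study the equation on the
whole unit tangent bundle of a flat surface, with emphasis on non-rational
holonomy. As for the periodic orbits, they are known to be dense in the phase
space of a rational polygon (\cite{Ma86}, \cite{BGKT98}). On flat tori and in
boxes their integrals can be analysed by Fourier series (see \cite{Il15}). We
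know of no earlier Liv\v{s}ic theorem for translation surfaces of higher genus.
Our method says nothing about irrational polygons.
\par
{\bf Contents.} \newline
Section~\ref{rays} describes the Teichm\"uller disc of $X$ and lists the results
from dynamics that we use.
\newline
In Section~\ref{division} we write $D_\theta$, up to a phase, as $U-\zeta$ with
$U$ unitary and $|\zeta|=1$, and divide $f$ by this operator. The division
leaves two obstructions: a remainder $F_*\in L^2(X)$ and a cohomology class
$\xi(\zeta)$ for each direction. Unitary operators of this kind, and the use of
the boundary behaviour of their resolvents, go back to Forni (\cite{Fo97}). The
division is a flat version of the recursion on Fourier modes in \cite{GK80} and
\cite{PSU15}.
\newline
Section~\ref{boundary} contains our substitute for the closing lemma. Like
\cite{Fo02} it studies Hodge theory along Teichm\"uller rays. The vanishing of
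the integrals forces $\xi$ to be the boundary value of both a holomorphic and an
antiholomorphic function on the disc, and this gives $\xi=0$.
\newline
In Section~\ref{remainder} we show $F_*=0$, using a Poincar\'e inequality that
is insensitive to long cylinders. The last two sections contain the main
theorems and the applications to billiards.
\par
{\bf Notation.} \newline
Functions and forms are complex-valued. We abbreviate $L^2=L^2(X)$, with norm
$\|\cdot\|$ and scalar product $\langle\cdot,\cdot\rangle$. Directions are
elements of $S^1=\RR/2\pi\ZZ$, and $\TT\subset\CC$ is the unit circle with its
probability measure. The two are always related by
$$\zeta=-e^{-2i\theta}.$$

\section{Orbits and Teichm\"uller rays} \label{rays}

{\bf Translation surfaces.} \newline
Throughout, $X$ is a compact Riemann surface of genus $g\geq1$ with a
holomorphic one-form $\omega=dz$ of area one, and $\Sigma$ is a non-empty finite
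set containing the zeros of $\omega$. We write $v_\theta$ for the unit vector
field and $T^\theta_\tau$ for the flow in direction $\theta$. Closed geodesics
are understood to avoid $\Sigma$. They sweep out cylinders, which are bounded by
saddle connections. Every orbit is considered with both of its orientations.
\newline
Let $\ell(X)$ be the length of the shortest saddle connection. The sets
$\{\ell\geq\varepsilon\}$ are compact in the stratum of surfaces of area one.
\par
\begin{Defi}
A function $f\in C(S^1,L^2)$ has {\em vanishing periodic integrals} if for every
cylinder, say of direction $\theta$, the integral of $f(\cdot,\theta)$ over
almost every closed geodesic in the cylinder is zero.
\end{Defi}
\par
This also applies to elements of $L^2$, viewed as independent of $\theta$.
\par
\begin{Lemma} \label{necessary}
If $f\in C(S^1,L^2)$ and $(*)$ holds for almost all $\theta$ with
$u\in L^2(S^1,W)$, then $f$ has vanishing periodic integrals.
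\end{Lemma}
\par
{\bf Proof:} Let $\varphi$ be a bounded function that is supported in a cylinder
of direction $\theta_0$ and constant along its closed geodesics. Then
$\int\varphi\,D_{\theta_0}w=0$ for all $w\in W$. Hence
$$\int_X\varphi f(\cdot,\theta)=\sin(\theta-\theta_0)
\int_X\varphi\,D_{\theta_0+\pi/2}\,u(\cdot,\theta).$$
The left side is continuous in $\theta$ and the last integral is square
integrable in $\theta$. So the left side vanishes at $\theta_0$.
\hfill $\Box$
\par
{\bf The Teichm\"uller disc.} \newline
For $|t|<1$ let $X_t$ be the translation surface given by
$$\omega_t=(dz+t\,d\bar z)/\sqrt{1-|t|^2}.$$
All the $X_t$ have the same underlying space, area form, straight segments and
cylinders. They also share the space $W$, the space of square integrable
one-forms and its subspace $Z$ of closed forms. What changes is the norm
$$\|p\,\omega_t+q\,\ol{\omega_t}\|_t^2=2\|p\|^2+2\|q\|^2 .$$
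The two summands on the left are the $(1,0)$-part and the $(0,1)$-part on $X_t$.
By Hodge theory $Z$ is the orthogonal sum of $dW$ and the harmonic forms of
$X_t$, and its orthogonal complement is $*dW$. Therefore
$$\dist_t(\alpha,Z)=\sup\Bigl\{\,\Bigl|\int_X\alpha\wedge du\Bigr| \;:\;
u\in W,\ \|du\|_t\leq1\Bigr\}. \eqno(1)$$
The {\em ray of $\zeta$} consists of the points $t=\tanh(r)\,\bar\zeta$ with
$r\geq0$. On it, $X_t$ is obtained from $X$ by contracting the direction $\theta$
by $e^{-r}$ and expanding the perpendicular direction by $e^r$. Hence for
$u\in W$ and $b\in L^2$
$$\|D_\theta u\|\leq e^{-r}\|du\|_t,\qquad
\|b\,(d\bar z+\zeta\,dz)\|_t=2e^{-r}\|b\|. \eqno(2)$$
Moreover, a segment of direction $\theta'$ that has length $L$ on $X$ and length
$L_t$ on $X_t$ satisfies
$$L\,|\sin(\theta'-\theta)|\leq e^{-r}L_t. \eqno(3)$$
\par
{\bf Input from dynamics.}
\par
\begin{Thm} \label{input}
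{\rm a)} {\rm(\cite{KMS86})} The flow $T^\theta$ is ergodic for almost every
$\theta$.
\newline
{\rm b)} {\rm(\cite{EM01} Thm.~5.2)}
$\sup_{0\leq\rho<1}\int_\TT\ell(X_{\rho\bar\zeta})^{-5/4}\,d\zeta<\infty$.
\newline
{\rm c)} {\rm(\cite{CE15} Thm.~1.1 with \cite{EMM15})} Suppose that $\Sigma$ is
the set of zeros of $\omega$, or one point if $g=1$. Let $\cU$ be a
neighbourhood of $X$ in its stratum. For almost every $\zeta$ there are points
$t_n\to\bar\zeta$ on the ray of $\zeta$ such that a rotation of $X_{t_n}$ lies
in $\cU$.
\end{Thm}
\par
If $\Sigma$ contains regular points, b) follows by passing to a cover that is
ramified at every point above $\Sigma$. Part c) is a consequence of the
equidistribution of almost every ray in the orbit closure of $X$.
\newline
A {\em return sequence} for $\zeta$ is a sequence
$t_n=\tanh(r_n)\bar\zeta$ with $r_n\to\infty$ and $\inf_n\ell(X_{t_n})>0$. By b)
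and Fatou's lemma almost every $\zeta$ has one.
\par
\begin{Lemma} \label{weak}
Suppose that $T^\theta$ is ergodic. Let $(\chi_n)$ be bounded in $L^2$, with
$\chi_n\circ T^\theta_\tau-\chi_n\to0$ in $L^1$ for every $\tau$. Then
$\int\chi_n\psi\to0$ for every $\psi\in L^2$ of mean zero.
\end{Lemma}
\par
{\bf Proof:} Every weak limit of $(\chi_n)$ is invariant, hence constant.
\hfill $\Box$
\par
We will also use that an $L^2$-function annihilated by $D_\theta$ on
$X\sms\Sigma$ is invariant under $T^\theta$. This holds because almost every
orbit avoids $\Sigma$.

\section{Division by a unitary operator} \label{division}

Fix a Lagrangian subspace $\Lambda\subset H^1(X,\RR)$, and let
$Z_\Lambda\subset Z$ consist of the forms whose class lies in
$\Lambda\otimes\CC$. For $\beta\in Z_\Lambda$ we have
$\int\beta\wedge\bar\beta=0$. So {\em on every $X_t$ the $(1,0)$-part and the
$(0,1)$-part of $\beta$ have the same norm.}
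\par
\begin{Lemma} \label{unitary}
There is a unitary operator $U$ on $L^2$ such that $Z_\Lambda$ consists of the
forms
$$\beta[b]=(Ub)\,dz+b\,d\bar z,\qquad b\in L^2 .$$
They satisfy
$$\beta[b](v_\theta)=e^{i\theta}(U-\zeta)b,\qquad
\|\beta[b]\|_t=\frac{2\,\|(1-tU)b\|}{\sqrt{1-|t|^2}}. \eqno(4)$$
\end{Lemma}
\par
{\bf Proof:} For $\beta=a\,dz+b\,d\bar z\in Z_\Lambda$ we have $\|a\|=\|b\|$,
so $\beta\mapsto b$ is injective. The image of $dW$ is closed of codimension
$g$, its orthogonal complement being given by the antiholomorphic forms. As $dW$
has codimension $g$ in $Z_\Lambda$, the map is bijective. The same holds for
$\beta\mapsto a$, and $U:b\mapsto a$ is unitary.
\newline
The first formula is $\beta(v_\theta)=e^{i\theta}a+e^{-i\theta}b$. The second
holds because the coefficient of $\ol{\omega_t}$ in $\beta$ is
$(b-ta)/\sqrt{1-|t|^2}$.
\hfill $\Box$
\par
Let $\pi(b)\in\Lambda\otimes\CC$ be the cohomology class of $\beta[b]$. With
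respect to a basis of $\Lambda$ it has coordinates $\langle b,e_j\rangle$ for
certain $e_1,\ldots,e_g\in L^2$. The form $\beta[b]$ is exact if and only if
$\pi(b)=0$.
\par
{\bf The resolvent.} \newline
For $G\in L^2$ we put
$$P_G(t)=(1-|t|^2)\,\|(1-tU)^{-1}G\|^2 .$$
By the spectral theorem this is the Poisson integral of a positive measure of
mass $\|G\|^2$. By Fatou's theorem it has a finite limit $p_G(\zeta)$ along the
ray of almost every $\zeta$, and $\int_\TT p_G\leq\|G\|^2$. Since $1-tU$ is
normal, (4) gives
$$\sqrt{P_G(t)}=\sup_{b\neq0}\frac{2\,|\langle b,G\rangle|}{\|\beta[b]\|_t}.
\eqno(5)$$
The resolvent of $U$ also solves the Beltrami equation of $X_t$. Indeed, with
$$b^+_t=t(1-tU)^{-1}G,\qquad b^-_t=-(U-\bar t\,)^{-1}G$$
one checks directly that
$$G\,dz+\beta[b_t^+]=\bigl((1-tU)^{-1}G\bigr)(dz+t\,d\bar z),\qquad
G\,dz+\beta[b_t^-]=b_t^-\,(d\bar z+\bar t\,dz). \eqno(6)$$
These forms are of type $(1,0)$ and $(0,1)$ on $X_t$ respectively. The first
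equation implies
$$\dist_t(G\,dz,Z)^2\leq 2P_G(t). \eqno(7)$$
\par
{\bf The two obstructions.} \newline
We call $f$ {\em odd} if $f(\cdot,\theta+\pi)=-f(\cdot,\theta)$. For odd $f$ the
function
$$F(\zeta)=e^{-i\theta}f(\cdot,\theta)=\sum_{n\in\ZZ}F_n\zeta^n,
\qquad F_n\in L^2,$$
depends only on $\zeta$.
\par
\begin{Prop} \label{divide}
Let $s\geq1$ and $F\in H^s(\TT,L^2)$, and put $F_*=\sum_nU^nF_n\in L^2$. There
is $b\in H^{s-1}(\TT,L^2)$ with
$$F(\zeta)=F_*+(U-\zeta)\,b(\zeta)\quad\text{for almost all }\zeta,\qquad
\|b\|_{H^{s-1}}\leq C_s\|F\|_{H^s}.$$
The constant $C_s$ depends only on $s$.
\end{Prop}
\par
{\bf Proof:} We define $b=\sum_k b_k\zeta^k$ by
$$b_k=-\sum_{n>k}U^{n-1-k}F_n\quad(k\geq0),\qquad
b_k=\sum_{n\leq k}U^{n-1-k}F_n\quad(k<0). \eqno(8)$$
For $F=F_n\zeta^n$ the required identity is the factorisation of $\zeta^n-U^n$,
so it suffices to prove the estimate. Choose $1/2<\sigma<s$. By Cauchy--Schwarz,
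for $k\geq0$,
$$\|b_k\|^2\leq C(1+k)^{1-2\sigma}\sum_{n>k}n^{2\sigma}\|F_n\|^2 .$$
Multiply by $(1+k)^{2s-2}$, sum over $k$ and use
$\sum_{0\leq k<n}(1+k)^{2s-2\sigma-1}\leq Cn^{2s-2\sigma}$. Negative $k$ are
treated in the same way.
\hfill $\Box$
\par
We set
$$\xi(\zeta)=\pi(b(\zeta)).$$
This is a square integrable function on $\TT$ with values in
$\Lambda\otimes\CC$. By (4),
$$f(\cdot,\theta)=e^{i\theta}F_*+\beta[b(\zeta)](v_\theta). \eqno(9)$$
So $(*)$ is solved once we know that $\xi=0$ and $F_*=0$.

\section{Boundary values on the Teichm\"uller disc} \label{boundary}

We first show that a fixed one-form looks more and more closed along a typical
ray.
\par
\begin{Lemma} \label{closed}
Let $G\in L^2$. For almost every $\zeta$ and every return sequence $(t_n)$ for
$\zeta$ we have $\dist_{t_n}(G\,dz,Z)\to0$.
\end{Lemma}
\par
{\bf Proof:} Suppose first that $G\in C_c^\infty(X\sms\Sigma)$ and that
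$T^\theta$ is ergodic. Write $d(G\,dz)=\psi\,dx\wedge dy$. Then $\psi$ has mean
zero and $\int G\,dz\wedge du=\int\psi u$. Let $u_n\in W$ have mean zero and
$\|du_n\|_{t_n}\leq1$. The surfaces $X_{t_n}$ stay in a compact set, so they
satisfy a uniform Poincar\'e inequality and $(u_n)$ is bounded in $L^2$. By (2),
$$\|u_n\circ T^\theta_\tau-u_n\|\leq|\tau|e^{-r_n}.$$
Lemma~\ref{weak} gives $\int\psi u_n\to0$, and (1) proves the claim for this $G$.
\newline
For general $G$ choose $G_m\in C_c^\infty(X\sms\Sigma)$ with
$\sum_m\|G-G_m\|^2<\infty$. Then $p_{G-G_m}(\zeta)\to0$ for almost all $\zeta$.
By (7) and the first step,
$$\limsup_n\dist_{t_n}(G\,dz,Z)^2\leq2\,p_{G-G_m}(\zeta)$$
for every $m$.
\hfill $\Box$
\par
From now on we assume one of the following two conditions.
\begin{itemize}
\item[(A)] The function $f$ is Lipschitz on $X\times S^1$, and its integrals over
all closed geodesics and saddle connections vanish.
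\item[(B)] The surface $X$ has enough cylinders, and $f\in H^1(S^1,L^2)$ has
vanishing periodic integrals.
\end{itemize}
In both cases $f\in H^1(S^1,L^2)$. In the rest of this section $f$ is odd, and we
consider the one-forms
$$\alpha_\zeta=F(\zeta)\,dz,\qquad\text{for which}\quad
\alpha_\zeta(v_\theta)=f(\cdot,\theta).$$
By Prop.~\ref{divide}, for almost all $\zeta$,
$$\alpha_\zeta=F_*\,dz+\beta[b(\zeta)]-b(\zeta)(d\bar z+\zeta\,dz). \eqno(10)$$
The next statement takes the place of the closing lemma.
\par
\begin{Prop} \label{exact}
Almost every $\zeta$ has a return sequence $(t_n)$ with
$\dist_{t_n}(\alpha_\zeta,dW)\to0$.
\end{Prop}
\par
{\bf Proof:} Given a return sequence, take the Hodge decomposition on $X_{t_n}$,
$$\alpha_\zeta=du_n+\eta_n+\kappa_n,$$
with $\eta_n$ harmonic and $\kappa_n$ orthogonal to $Z$. By (10), (2) and
Lemma~\ref{closed} we have $\|\kappa_n\|_{t_n}\to0$ for almost every $\zeta$. It
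remains to show $\|\eta_n\|_{t_n}\to0$. The constants $K$ below may depend on
$\zeta$ and on the sequence, but not on $n$.
\par
{\em Case} (A). Take any return sequence, and assume that $T^\theta$ is ergodic.
By compactness each $X_{t_n}$ has a triangulation by saddle connections with the
following properties. Its edges have length at most $K$, its triangles have area
at least $1/K$, and a harmonic form of norm one has integral at most $K$ in
absolute value over each edge. The number of edges depends only on the stratum.
\newline
Let $e$ be an edge, oriented so that its direction $\theta_e$ on $X$ is within
$\pi/2$ of $\theta$. Since $f(\cdot,\theta_e)$ has integral zero over $e$ and $f$
is Lipschitz, (3) gives
$$\Bigl|\int_e\alpha_\zeta\Bigr|
=\Bigl|\int_e\bigl(f(\cdot,\theta)-f(\cdot,\theta_e)\bigr)|dz|\Bigr|
\leq Ke^{-r_n}. \eqno(11)$$
Choose a harmonic form $\eta$ of norm one on $X_{t_n}$ with
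$\int\eta_n\wedge\eta=\|\eta_n\|_{t_n}$. Let $\eta'$ be the form that is
constant on each triangle and has the same integrals over the edges as $\eta$. It
is closed and cohomologous to $\eta$, and $\|\eta'\|_{t_n}\leq K$.
\newline
On each triangle write $\eta'=d\chi_n$, with $\chi_n$ affine and zero at one
vertex. Then $\chi_n$ and its gradient on $X_{t_n}$ are bounded by $K$, and the
jump of $\chi_n$ across each edge is constant along that edge. Stokes' formula on
the triangles gives
$$\int_X\alpha_\zeta\wedge\eta'=\int_X\chi_n\,d\alpha_\zeta
+\sum_ec_e\int_e\alpha_\zeta,\qquad|c_e|\leq K .$$
The sum tends to zero by (11).
\newline
The form $d\alpha_\zeta$ has a bounded density of mean zero. The map
$T^\theta_\tau$ moves points by $|\tau|e^{-r_n}$ on $X_{t_n}$, so the points whose
path meets an edge have total area at most $K|\tau|e^{-r_n}$. Hence
$\chi_n\circ T^\theta_\tau-\chi_n\to0$ in $L^1$, and
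$\int\chi_n\,d\alpha_\zeta\to0$ by Lemma~\ref{weak}. We conclude that
$$\|\eta_n\|_{t_n}=\int\alpha_\zeta\wedge\eta'-\int\kappa_n\wedge\eta'
\longrightarrow0 .$$
\par
{\em Case} (B). Marked regular points play no role in this case, so we take
$\Sigma$ as in Thm.~\ref{input}~c). Choose finitely many cylinders on $X$ whose
core curves span $H_1(X,\RR)$. They persist in a relatively compact neighbourhood
$\cU$ of $X$, with circumference at most $K$ and area at least $1/K$. On $\cU$ the
norm of a harmonic form is at most $K$ times its largest period over these core
curves. We take the return sequence provided by Thm.~\ref{input}~c).
\newline
For a cylinder $C$ and a square integrable form $\alpha$ let $I_C(\alpha)$ be the
mean value of $\int_\gamma\alpha$ over the closed geodesics $\gamma$ of $C$. It
does not depend on $t$, and it is the period if $\alpha$ is closed. If $L_t(C)$
denotes the circumference on $X_t$, then
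$$|I_C(\alpha)|\leq L_t(C)\,\area(C)^{-1/2}\,\|\alpha\|_t. \eqno(12)$$
The map $F:\TT\to L^2$ is absolutely continuous, hence differentiable almost
everywhere. So we may assume that $\|F(\zeta)-F(\zeta')\|\leq K|\zeta-\zeta'|$
for all $\zeta'$.
\newline
Let $C$ be one of the chosen cylinders on $X_{t_n}$, let $\theta'$ be its
direction on $X$, and put $\zeta'=-e^{-2i\theta'}$. By assumption
$I_C(\alpha_{\zeta'})=0$. Using (12) with $t=0$ and then (3), we get
$$|I_C(\alpha_\zeta)|=|I_C(\alpha_\zeta-\alpha_{\zeta'})|
\leq K\,L_0(C)\,|\sin(\theta-\theta')|\leq Ke^{-r_n}.$$
Also $I_C(\kappa_n)\to0$, by (12) with $t=t_n$. Thus the periods of $\eta_n$ over
the chosen core curves tend to zero, and so does $\|\eta_n\|_{t_n}$.
\hfill $\Box$
\par
\begin{Prop} \label{xizero}
We have $\xi=0$, and $\pi(U^kF_*)=0$ for all $k\in\ZZ$.
\end{Prop}
\par
{\bf Proof:} Define $b_t^\pm$ as in (6) with $G=F_*$, and put
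$\Phi^\pm(t)=\pi(b_t^\pm)$. Explicitly,
$$\Phi^+(t)=\sum_{k\geq0}\pi(U^kF_*)\,t^{k+1},\qquad
\Phi^-(t)=-\sum_{k\geq0}\pi(U^{-k-1}F_*)\,\bar t^{\,k}. \eqno(13)$$
By the spectral theorem the coordinates of $\Phi^+/t$ and of $\ol{\Phi^-}$ are
Cauchy integrals of finite complex measures. They therefore lie in the Hardy
class of exponent $1/2$ and have radial limits almost everywhere
(\cite{Du70} Thm.~3.5).
\newline
We claim that for almost every $\zeta$ both $\Phi^+$ and $\Phi^-$ tend to
$\xi(\zeta)$ along the ray of $\zeta$. By Prop.~\ref{exact}, (10) and (2) there
are a return sequence $(t_n)$ and functions $u_n\in W$ such that
$$\varrho_n=F_*\,dz+\beta[b(\zeta)]-du_n$$
satisfies $\|\varrho_n\|_{t_n}\to0$. Fix a sign. The form
$$\bigl(F_*\,dz+\beta[b^\pm_{t_n}]\bigr)-\varrho_n$$
lies in $Z_\Lambda$. So it equals $\beta[c_n]$ for some $c_n\in L^2$, and
$\pi(c_n)=\Phi^\pm(t_n)-\xi(\zeta)$.
\newline
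By (6) the form in brackets is of pure type on $X_{t_n}$. Hence one of the two
type components of $\beta[c_n]$ agrees with that of $-\varrho_n$. The two
components have equal norms, so
$\|\beta[c_n]\|_{t_n}\leq\sqrt2\,\|\varrho_n\|_{t_n}$. Now (5) gives
$$|\langle c_n,e_j\rangle|\leq\tfrac12\sqrt{P_{e_j}(t_n)}\,
\|\beta[c_n]\|_{t_n}\longrightarrow0,$$
because $P_{e_j}$ has a finite limit along almost every ray. This proves the
claim.
\newline
The boundary values are square integrable. By Smirnov's theorem (\cite{Du70}
Thm.~2.11) the coordinates of $\Phi^+$ and $\ol{\Phi^-}$ lie in the Hardy class
of exponent $2$. Thus both series in (13) are the Fourier series of the function
$t\mapsto\xi(\bar t\,)$ on $\TT$. The first has only positive frequencies and the
second has none, so both vanish.
\hfill $\Box$

\section{The remainder} \label{remainder}

The results of this section hold on every translation surface. We call $u\in W$
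{\em level} if on each cylinder the mean value of $u$ over a closed geodesic does
not depend on the geodesic. This notion is the same on all the $X_t$.
\newline
On a surface with a long thin cylinder the constant in the Poincar\'e inequality
can be of order $\ell^{-1}$, which is too large for Thm.~\ref{input}~b). Level
functions do better.
\par
\begin{Lemma} \label{poincare}
Let $Y$ be a surface of area one in the stratum of $X$, and let $u$ be a level
function on $Y$. Then
$$\inf_{c\in\CC}\int_Y|u-c|\leq K\,\ell(Y)^{-1/2}\,\|du\|,$$
where $K$ depends only on the stratum.
\end{Lemma}
\par
{\bf Proof:} We may assume that $u$ is real. Note that $\ell=\ell(Y)<2$. A ball
of radius at most $\ell/10$ is isometric to a ball in a flat cone of angle
$2\pi m$ with $m\leq2g-1$, and these cones are bi-Lipschitz equivalent to the
plane. So there are a constant $\lambda\geq2$ and a radius
$\varepsilon=\ell/(10\lambda)$ with the following property. For every $p$ the
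mean oscillation of $u$ on $B(p,2\varepsilon)$ is at most
$K\|du\|_{L^2(B(p,\lambda\varepsilon))}$.
\newline
Let $h(p)$ be the mean value of $u$ on $B(p,\varepsilon)$. This is a continuous
function of $p$. If $d(p,q)\leq3$, place points at distance $\varepsilon$ along a
shortest path from $p$ to $q$. There are at most $1+3/\varepsilon$ of them, and
the balls of radius $\lambda\varepsilon$ around them have bounded overlap. By
Cauchy--Schwarz,
$$|h(p)-h(q)|\leq A:=K\varepsilon^{-1/2}\|du\|\qquad\text{if }d(p,q)\leq3.
\eqno(14)$$
Now suppose that $d(p,\Sigma)>2$. The flat disc of radius $2$ around $p$ is
immersed in $Y$. The concentric disc of radius $1$ has area greater than one, so
two of its points, differing by a vector $w$ with $|w|<2$, have the same image.
The same is then true for any two points of the large disc that differ by $w$.
Hence $p$ lies in a cylinder $C$ of circumference less than $2$, at distance more
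than $1$ from its boundary.
\newline
Let $m_C$ be the common mean value of $u$ over the closed geodesics of $C$. On a
closed geodesic at distance more than $\varepsilon$ from the boundary, $h$ also
has mean value $m_C$. By (14) we have $|h-m_C|\leq A$ on such a geodesic. Choose
$q\in C$ at distance $2\varepsilon$ from the boundary. Then $d(q,\Sigma)\leq3$ and
$|h(p)-h(q)|\leq2A$.
\newline
So for every $p\in Y$ the value $h(p)$ is within $3A$ of the finite set
$h(\Sigma)$. Since $Y$ is connected, $h(Y)$ is an interval of length at most
$6|\Sigma|A$. Finally cover $Y$ by the balls of radius $\varepsilon$ around a
maximal $\varepsilon$-separated set. Their total area is bounded, and on each of
them the mean value of $|u-h(\text{centre})|$ is at most $K\|du\|$. The lemma
follows.
\hfill $\Box$
\par
\begin{Prop} \label{nothing}
Let $\cR$ be the space of all $b\in L^2$ that have vanishing periodic integrals
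and satisfy $\pi(U^kb)=0$ for all $k\in\ZZ$. Then $\cR=0$.
\end{Prop}
\par
{\bf Proof:} The space $\cR$ is closed. For $b\in\cR$ the forms $\beta[b]$ and
$\beta[U^{-1}b]$ are exact, so their integrals over almost all closed geodesics
vanish. By (4) both $Ub$ and $U^{-1}b$ have vanishing periodic integrals. Hence
$U\cR=\cR$, and the orthogonal projection onto $\cR$ commutes with $U$.
\newline
Write $\beta[b]=du$ for $b\in\cR$. Both $\partial_zu=Ub$ and
$\partial_{\bar z}u=b$ have vanishing periodic integrals. So does the derivative
of $u$ in the direction transverse to any cylinder. This means that $u$ is level.
\newline
Let $G\in C_c^\infty(X\sms\Sigma)$ and let $G'$ be its projection to $\cR$. Since
$(1-tU)\cR=\cR$, the argument for (5) gives
$$\sqrt{P_{G'}(t)}=\sup_{0\neq b\in\cR}
\frac{2\,|\langle b,G\rangle|}{\|\beta[b]\|_t}.$$
We estimate the right side in two ways. First,
$\langle b,G\rangle=-\int(u-c)\,\partial_{\bar z}\ol G$ for every constant $c$.
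Lemma~\ref{poincare}, applied on $X_t$, gives
$$P_{G'}(t)\leq K_G\,\ell(X_t)^{-1}.$$
By Thm.~\ref{input}~b) the harmonic function $P_{G'}$ is bounded in $L^{5/4}$ on
the circles $|t|=\rho$. It is therefore the Poisson integral of its radial
limits.
\newline
Second, $2|\langle b,G\rangle|=|\int\ol G\,dz\wedge du|$. So (1) gives
$$\sqrt{P_{G'}(t)}\leq\dist_t(\ol G\,dz,Z).$$
By Lemma~\ref{closed} the radial limits vanish almost everywhere.
\newline
Hence $\|G'\|^2=P_{G'}(0)=0$. As the functions $G$ are dense in $L^2$, we obtain
$\cR=0$.
\hfill $\Box$

\section{The cohomological equation} \label{main}

\begin{Prop} \label{solve}
Assume {\rm(A)} or {\rm(B)}, and let $f\in H^s(S^1,L^2)$ with $s\geq1$. Then
$(*)$ has a unique solution $u\in H^{s-1}(S^1,W)$ with mean zero in almost every
direction. It satisfies
$$\|du\|_{H^{s-1}(S^1,L^2)}\leq C_s\|f\|_{H^s(S^1,L^2)},$$
where $C_s$ depends only on $s$.
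\end{Prop}
\par
{\bf Proof:} Orbits can be reversed, so the odd and the even part of $f$ satisfy
the same assumption as $f$. Multiplication by $e^{i\theta}$ preserves the
assumptions, commutes with $D_\theta$ and turns even functions into odd ones. We
may thus suppose that $f$ is odd.
\newline
By Prop.~\ref{xizero} we have $\beta[b(\zeta)]=du(\cdot,\theta)$ for a unique
$u(\cdot,\theta)\in W$ of mean zero, and $\|du(\cdot,\theta)\|=2\|b(\zeta)\|$.
Prop.~\ref{divide} gives the regularity of $u$ and the estimate. Equation (9) now
reads
$$f(\cdot,\theta)-e^{i\theta}F_*=D_\theta u(\cdot,\theta).$$
By Lemma~\ref{necessary} the left side has vanishing periodic integrals, and hence
so does $F_*$. Together with Prop.~\ref{xizero} this says $F_*\in\cR$. So $F_*=0$
by Prop.~\ref{nothing}. Uniqueness follows from Thm.~\ref{input}~a).
\hfill $\Box$
\par
\begin{Thm} \label{ThmA}
Let $X$ be any translation surface, and let $f$ be a Lipschitz function on
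$X\times S^1$ that lies in $H^s(S^1,L^2)$ for some $s>3/2$. The following are
equivalent.
\begin{itemize}
\item[i)] The integrals of $f$ over all closed geodesics and all saddle
connections vanish.
\item[ii)] There is a continuous function $u$ on $X\times S^1$ that vanishes on
$\Sigma\times S^1$ and satisfies $(*)$ along every orbit.
\end{itemize}
The function $u$ is unique, and $du\in H^{s-1}(S^1,L^2)$.
\end{Thm}
\par
{\bf Proof:} Clearly ii) implies i), and uniqueness follows from ergodicity.
Assume i), and let $u$ be the solution from Prop.~\ref{solve}. Since $s-1>1/2$,
the map $\theta\mapsto u(\cdot,\theta)\in W$ is continuous. So $(*)$ holds in
$L^2$ for every $\theta$.
\newline
Fix $\delta>0$, small compared with $\ell(X)$. Consider an embedded square
$[0,\delta]^2$ whose interior avoids $\Sigma$, with coordinates $(x',y')$ such
that $\partial_{x'}=D_\theta$. On it
$$u(x',y',\theta)=w(y')+\int_0^{x'}f(\tau,y',\theta)\,d\tau .$$
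The integral is Lipschitz. Hence $w'$ is bounded in $L^2([0,\delta])$ in terms of
$\delta$, $\|du(\cdot,\theta)\|$ and the Lipschitz norm of $f$. So
$u(\cdot,\theta)$ is H\"older continuous with exponent $1/2$ on the closed square,
uniformly in $\theta$ and in the square.
\newline
Every ball of radius $\delta/4$ is covered by a chain of boundedly many such
squares, consecutive ones overlapping in an open set. Near a point of $\Sigma$ one
takes squares that have this point on their boundary. Thus the functions
$u(\cdot,\theta)$ are equicontinuous on $X$. They depend continuously on $\theta$
in $L^2$, so $u$ is continuous on $X\times S^1$. By continuity $(*)$ holds along
every orbit, including the saddle connections.
\newline
If a saddle connection of direction $\theta'$ joins $z$ to $z'$, then i) gives
$u(z,\theta')=u(z',\theta')$. Suppose that $\zeta$ has a return sequence, and take
the triangulations of $X_{t_n}$ from the proof of Prop.~\ref{exact}. Their edges
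connect all points of $\Sigma$. They have length at least $\ell(X)$ on $X$, so by
(3) their directions, suitably oriented, tend to $\theta$. Hence
$u(\cdot,\theta)$ is constant on $\Sigma$. This holds for almost every $\theta$,
and by continuity for all. Subtracting this constant from $u(\cdot,\theta)$ proves
ii).
\hfill $\Box$
\par
\begin{Thm} \label{ThmB}
Suppose that $X$ has enough cylinders, and let $f\in H^s(S^1,L^2)$ with
$s\geq1$. Then $f$ has vanishing periodic integrals if and only if $(*)$ has a
solution in $H^{s-1}(S^1,W)$.
\newline
If $X$ does not have enough cylinders, there is
$f\in C_c^\infty((X\sms\Sigma)\times S^1)$ with vanishing periodic integrals for
which $(*)$ has no solution in $L^2(S^1,W)$.
\end{Thm}
\par
{\bf Proof:} The first part is Lemma~\ref{necessary} together with
Prop.~\ref{solve}. For the second, take a non-zero cohomology class that vanishes
on all closed geodesics. Represent it by a smooth closed form $\beta$ that is zero
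near $\Sigma$, and put $f(\cdot,\theta)=\beta(v_\theta)$.
\newline
If $u$ is a solution, then for almost all $\theta$
$$\beta-du(\cdot,\theta)=\varphi_\theta\,{\rm Im}(e^{-i\theta}\omega)$$
with $\varphi_\theta\in L^2$. This form is closed, so $D_\theta\varphi_\theta=0$ on
$X\sms\Sigma$. Hence $\varphi_\theta$ is constant for almost all $\theta$. The
class of $\beta$ is then a multiple of the class of
${\rm Im}(e^{-i\theta}\omega)$ for two non-parallel directions $\theta$. This
forces it to be zero, a contradiction.
\hfill $\Box$
\par
The loss of one derivative in $\theta$ cannot be avoided. Let $\varphi\neq0$ be a
smooth function of the height, compactly supported in a cylinder of direction
$\theta_0$. Let $u=|\theta-\theta_0|^a\varphi$ for $\theta$ near $\theta_0$, with
$a>0$ not an integer. Then
$f=\sin(\theta-\theta_0)|\theta-\theta_0|^a\varphi'$ has exactly one more
derivative in $\theta$ than $u$.
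\par
Let $\cS$ be the space of smooth functions on $(X\sms\Sigma)\times S^1$ all of
whose partial derivatives with respect to $x$, $y$ and $\theta$ are square
integrable.
\par
\begin{Cor} \label{smooth}
If $X$ has enough cylinders and the integrals of $f\in\cS$ over all closed
geodesics vanish, then $(*)$ has a solution in $\cS$.
\end{Cor}
\par
{\bf Proof:} Let $u[f]$ be the solution of mean zero. It lies in $H^s(S^1,W)$ for
all $s$. The functions $\partial_xf$ and $\partial_yf$ lie in $\cS$ and again have
vanishing periodic integrals. In each direction the difference
$\partial_xu[f]-u[\partial_xf]$ is square integrable, has mean zero and is
annihilated by $D_\theta$ on $X\sms\Sigma$. By ergodicity it vanishes. The same
holds for $\partial_y$, and we conclude by induction.
\hfill $\Box$
\par
\begin{Cor} \label{tensors}
Assume {\rm(A)} or {\rm(B)}. If $f$ is a trigonometric polynomial of degree at
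most $m$ in $\theta$, then the solution of mean zero has degree at most $m-1$.
\end{Cor}
\par
{\bf Proof:} If $F_n=0$ outside $n_1\leq n\leq n_2$, where $n_1\leq0\leq n_2$,
then by (8) $b_k=0$ outside $n_1\leq k\leq n_2-1$. Apply this to the odd part of
$f$ and to $e^{i\theta}$ times the even part.
\hfill $\Box$
\par
In the language of integral geometry, a symmetric tensor field of any order whose
integrals vanish as in (A) or (B) is a symmetrised derivative.

\section{Billiards and surfaces with enough cylinders} \label{examples}

\subsection{Rational polygons}

Let $P$ be a polygon such that the linear parts of the reflections in its sides
generate a finite group $\Gamma$. A function on $P\times S^1$ is an
{\em observable} if at each point of a side it takes the same value on a direction
and on its reflection. A {\em generalised diagonal} is a billiard orbit that joins
two vertices. The sides count as generalised diagonals.
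\par
\begin{Cor} \label{billiard}
Let $f$ be an observable such that $f$ and $\partial_\theta f$ are Lipschitz. The
integrals of $f$ over all periodic orbits and all generalised diagonals vanish if
and only if $f$ is the derivative along the billiard flow of a continuous
observable that vanishes at the vertices.
\end{Cor}
\par
{\bf Proof:} Let $X$ be the unfolding of $P$ and let $\Sigma$ be the preimage of
the vertices. Observables correspond to $\Gamma$-invariant functions on
$X\times S^1$. Closed geodesics project to periodic orbits, traversed once or
twice, and saddle connections project to generalised diagonals. Apply
Thm.~\ref{ThmA} with $s=2$. The solution is $\Gamma$-invariant because it is
unique.
\hfill $\Box$
\par
In the same way Thm.~\ref{ThmB} applies to $P$ whenever the unfolding has enough
cylinders. It involves only the periodic orbits, and it requires no continuity of
$f$ in the position.

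\subsection{Enough cylinders}

\begin{Prop} \label{enough}
The surface $X$ has enough cylinders in each of the following cases.
\begin{itemize}
\item[a)] It is the unfolding of an acute rational triangle.
\item[b)] Its $\GL_2^+(\RR)$-orbit closure has rank $k$ and a field of definition
of degree $d$ with $kd=g$.
\end{itemize}
\end{Prop}
\par
{\bf Proof:} a) The double of the triangle, with the vertices removed, has a
fundamental group that is free on loops $x,y$ around two vertices. The surface
$X\sms\Sigma$ is a cyclic cover of it. So for some $N$ it is dominated by the
cover with group $(\ZZ/N)^2$. Let $Y$ be the compactification of that cover.
\newline
The kernel of the map to $(\ZZ/N)^2$ is normally generated by $x^N$, $y^N$ and
$xy^{-1}x^{-1}y$. The lifts of the first two loops are trivial in $Y$. Hence the
lifts of the third span $H_1(Y,\RR)$, and their images span $H_1(X,\RR)$.
\newline
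The Fagnano orbit, which joins the feet of the altitudes, meets the three sides in
turn. In terms of the corresponding reflections $a,b,c$ we may take $x=ab$ and
$y=bc$. Traversed twice, the orbit is a closed geodesic on the double in the class
$(abc)^2=xy^{-1}x^{-1}y$. So the curves above are homotopic to closed geodesics.
\par
b) Let $\cM$ be the orbit closure, taken without marked points. The dimension of
the span of the closed geodesics is an invariant and lower semicontinuous function
on $\cM$. It is therefore maximal on an open invariant set, which contains $X$. On
this set the spans form a local system defined over $\QQ$.
\newline
By \cite{EMM15} the complement of this set is a finite union of proper affine
invariant submanifolds, so the local system extends to $\cM$. Its annihilator is a
flat subbundle of $H^1$ defined over $\QQ$. It is a proper subbundle, since closed
geodesics exist (\cite{Ma86}) and $\omega$ has non-zero periods on them.
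\newline
If $kd=g$, then $H^1$ is the direct sum of $d$ simple, pairwise non-isomorphic flat
bundles that are Galois conjugate to each other (\cite{Wr14} Thm.~1.5). Such a sum
has no non-zero proper flat subbundle defined over $\QQ$. So the annihilator
vanishes.
\hfill $\Box$
\par
{\bf Examples:} i) Case b) covers all surfaces whose orbit is dense in a component
of a stratum, hence almost all surfaces. It also covers the Veech surfaces with
trace field of degree $g$, and all surfaces of genus two that do not cover a torus.
\newline
ii) The Eierlegende Wollmilchsau (see \cite{HS08}) is a torus cover of genus three
with two homologous cylinders in each periodic direction. The sum of their core
curves is pulled back from the torus, so the closed geodesics span a subspace of
dimension two. On this surface the saddle connections cannot be omitted from
Thm.~\ref{ThmA}. We do not know whether this can happen for the unfolding of a
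planar polygon.

\begin{thebibliography}{BGKT98}

\bibitem[BGKT98]{BGKT98} M.~Boshernitzan, G.~Galperin, T.~Kr\"uger,
S.~Troubetzkoy, {\em Periodic billiard orbits are dense in rational polygons},
Trans. Amer. Math. Soc. 350 (1998), 3523--3535.

\bibitem[CE15]{CE15} J.~Chaika, A.~Eskin, {\em Every flat surface is Birkhoff and
Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015), 1--23.

\bibitem[Du70]{Du70} P.~Duren, {\em Theory of $H^p$ spaces}, Academic Press, 1970.

\bibitem[EM01]{EM01} A.~Eskin, H.~Masur, {\em Asymptotic formulas on flat
surfaces}, Ergodic Theory Dynam. Systems 21 (2001), 443--478.

\bibitem[EMM15]{EMM15} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, {\em Isolation,
equidistribution, and orbit closures for the ${\rm SL}(2,\RR)$ action on moduli
space}, Ann. of Math. 182 (2015), 673--721.

\bibitem[Fo97]{Fo97} G.~Forni, {\em Solutions of the cohomological equation for
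area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146
(1997), 295--344.

\bibitem[Fo02]{Fo02} G.~Forni, {\em Deviation of ergodic averages for
area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002),
1--103.

\bibitem[Fo21]{Fo21} G.~Forni, {\em Sobolev regularity of solutions of the
cohomological equation}, Ergodic Theory Dynam. Systems 41 (2021), 685--789.

\bibitem[FM25]{FM25} G.~Forni, N.~Moll, {\em Cohomological equation for geodesic
flows on flat surfaces}, preprint (2025).

\bibitem[GK80]{GK80} V.~Guillemin, D.~Kazhdan, {\em Some inverse spectral results
for negatively curved $2$-manifolds}, Topology 19 (1980), 301--312.

\bibitem[HS08]{HS08} F.~Herrlich, G.~Schmith\"usen, {\em An extraordinary origami
curve}, Math. Nachr. 281 (2008), 219--237.

\bibitem[Il15]{Il15} J.~Ilmavirta, {\em On Radon transforms on tori}, J. Fourier
Anal. Appl. 21 (2015), 370--382.

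\bibitem[KMS86]{KMS86} S.~Kerckhoff, H.~Masur, J.~Smillie, {\em Ergodicity of
billiard flows and quadratic differentials}, Ann. of Math. 124 (1986), 293--311.

\bibitem[Li72]{Li72} A.~N.~Liv\v{s}ic, {\em Cohomology of dynamical systems}, Izv.
Akad. Nauk SSSR Ser. Mat. 36 (1972), 1296--1320.

\bibitem[LMM86]{LMM86} R.~de~la~Llave, J.~M.~Marco, R.~Moriy\'on, {\em Canonical
perturbation theory of Anosov systems and regularity results for the Liv\v{s}ic
cohomology equation}, Ann. of Math. 123 (1986), 537--611.

\bibitem[MMY05]{MMY05} S.~Marmi, P.~Moussa, J.-C.~Yoccoz, {\em The cohomological
equation for Roth-type interval exchange maps}, J. Amer. Math. Soc. 18 (2005),
823--872.

\bibitem[Ma86]{Ma86} H.~Masur, {\em Closed trajectories for quadratic
differentials with an application to billiards}, Duke Math. J. 53 (1986),
307--314.

\bibitem[PSU15]{PSU15} G.~Paternain, M.~Salo, G.~Uhlmann, {\em Invariant
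distributions, Beurling transforms and tensor tomography in higher dimensions},
Math. Ann. 363 (2015), 305--362.

\bibitem[Wr14]{Wr14} A.~Wright, {\em The field of definition of affine invariant
submanifolds of the moduli space of abelian differentials}, Geom. Topol. 18
(2014), 1323--1341.

\end{thebibliography}

\end{document}
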